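\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Comment}
\newtheorem{example}{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ep}{{\mathrm{E}}}
\renewcommand{\Pr}{{\mathrm{P}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title[Moment Comparison Bounds]{Moment Comparison Bounds for Maxima of Arbitrary Random Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The method of moments proves central limit theorems without using independence, but in high dimensions it has required a number of moments that is polynomial in the dimension. Here we show that a polylogarithmic number suffices for maxima and rectangles. If an arbitrary random vector in $\RR^p$ has the same mixed moments up to order $K$ as a Gaussian vector with any covariance matrix, then the two vectors assign the same probability to every rectangle, up to an error $C\log^{3/2}(pK)/\sqrt K$. The bound is sharp up to logarithmic factors and is stable under perturbation of the moments. As an application, we obtain a high-dimensional central limit theorem under cumulant conditions alone. We also show that, in the central limit theorem for sums, $K$-wise independence can replace independence. Finally, with the help of an anti-concentration inequality for Rademacher sums, we prove that $K$-wise independent signs reproduce the probability of every polytope with $p$ facets, up to the same error.
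\end{abstract}

\maketitle

\section{Introduction}

We bound the Kolmogorov distance between an arbitrary random vector $X$ in $\RR^p$ and a Gaussian vector $Y$, and hence between their maxima, in terms of finitely many moments. In its simplest form, the result says that if all mixed moments of $X$ and $Y$ agree up to order $K$, then
\begin{equation}\label{eq: intro}
\rho(X,Y):=\sup_{t\in\RR^p}|\Pr(X\le t)-\Pr(Y\le t)|\le C\,\frac{\log^{3/2}(pK)}{\sqrt K},
\end{equation}
where $C$ is a universal constant. Thus slightly more than $\log^3p$ moments determine the distribution of the maximum asymptotically. This carries the logarithmic dependence on dimension in the comparison theorem of Chernozhukov, Chetverikov and Kato \cite{CCK15}, where both vectors are Gaussian, over to the case where only one of them is. The bound has three features. (i) Nothing else is assumed about $X$: it need not be a sum, and it need not have a density or a Stein kernel. (ii) The covariance matrix is arbitrary and may be singular. (iii) The rate $K^{-1/2}$ cannot be improved, and a power of $\log p$ is necessary. The theorem also allows the moments to agree only approximately.

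Gaussian approximation of maxima in dimensions much larger than the sample size $n$ was developed in \cite{CCK13,CCK17}. For sums of independent vectors the theory is now nearly complete. After the work in \cite{CCKK22,CCK23,GZ26,AL26}, the rate $n^{-1/2}$ was established, up to logarithms and for arbitrary covariance matrices, in \cite{CCKK26} and \cite{LM26}. These proofs replace or resample one summand at a time. So do the arguments of \cite{DZ20,CMU26}, which match higher moments of independent summands, while extensions to time series such as \cite{ZW17} work with nearly independent blocks. For a single random variable, the method of cumulants needs no such structure, which is why it is a standard tool for point processes, random graphs and spin systems (see \cite{SS91,DJS22}). We know of no earlier version of that method for maxima with arbitrary covariance and logarithmic dependence on $p$. Proposition \ref{prop: cumulants} supplies one. In addition, Theorem \ref{thm: limited} shows that the central limit theorem of \cite{CCKK26} survives when only small groups of summands are independent.

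The number of moments needed to determine the probability of a polytope has also been studied in theoretical computer science, where it governs derandomization and testable learning \cite{GKK23}. For one half-space, about $\epsilon^{-2}$ moments give error $\epsilon$. This is classical in the Gaussian case \cite{A65}, and was proved for random signs in \cite{DGJSV10}. For general intersections of $p$ half-spaces, all previous bounds known to us require a number of moments that is at least polynomial in $p$ \cite{DKN10,GOWZ10,KSV26}. Polylogarithmic dependence was known for specially constructed pseudorandom distributions \cite{HKM12,CDS19,OST22}, and, for the polytopes that encode CNF formulas, by a theorem of Bazzi \cite{B09}. Corollary \ref{cor: polytopes} and Theorem \ref{thm: signs} show that $O(\epsilon^{-2}\log^3(p/\epsilon))$ moments suffice for all polytopes, both in the Gaussian case and for random signs.

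Our proofs bound indicators by sums of squares of polynomials. The starting point is Razborov's proof \cite{R09} of Bazzi's theorem, in which a very accurate $L^2$ approximation is multiplied by a single clause and then squared. The indicator of a polytope has no sufficiently accurate approximation of low degree, and a half-space is not a low degree polynomial. We get around both obstacles by giving up a thin layer near the boundary, and we control that layer by anti-concentration. The smooth max weights are those used in \cite{C05,CCK15}. Taylor expansion of a band-limited step function is borrowed from \cite{KNW10,DKN10}, and the separate treatment of large coefficients from \cite{DGJSV10,OST22}.

Section \ref{sec: comparison} states the comparison bound and the central limit theorem under cumulant conditions. Section \ref{sec: limited} treats limited independence and the anti-concentration inequality that it requires. Sections \ref{sec: proofs 2} and \ref{sec: proofs 3} contain the proofs, except for one technical lemma, which is proved in the Appendix.

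{\bf Notation}. Inequalities between vectors are coordinatewise, and adding a scalar to a vector means adding it to every coordinate. We write $|v|_\infty=\max_j|v_j|$ and $\|\cdot\|_2$ for the $L^2$ norm of a random variable. The letters $c,C$ denote positive universal constants whose values may vary, and $K\ge2$ is an integer. The standard Gaussian density and distribution function are $\phi$ and $\Phi$. For a tensor $T$ of order $m$ on $\RR^p$, let
\[
\|T\|_*=\inf\Big\{\sum_a|c_a| : T=\sum_a c_a\,v_{a1}\otimes\cdots\otimes v_{am},\ |v_{al}|_\infty\le1\Big\}.
\]
This norm is invariant under permutations of the factors, and $\|T\otimes T'\|_*\le\|T\|_*\|T'\|_*$. For $z\in\RR^p$ put $z_0=0$, and define the smooth max weights
\[
\pi_j(z)=e^{z_j}\Big/\sum_{l=0}^pe^{z_l},\qquad 0\le j\le p.
\]

\section{Comparison Bounds and the Method of Cumulants}\label{sec: comparison}

\subsection{Comparison bounds}

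Let $Y$ be a centered Gaussian vector in $\RR^p$ whose covariance matrix $\Sigma$ has unit diagonal, and let $a_p=\Ep[\max_jY_j]$. Let $X$ be any random vector in $\RR^p$ with $\Ep|X|_\infty^K<\infty$. Its Hermite moments are the symmetric tensors $h_1,\dots,h_K$ defined by the identity of formal power series
\begin{equation}\label{eq: hermite moments}
e^{-z^T\Sigma z/2}\,\Ep[e^{z^TX}]=1+\sum_{m\ge1}\frac{\langle h_m,z^{\otimes m}\rangle}{m!},
\end{equation}
read up to degree $K$. For example, $h_1=\Ep[X]$ and $h_2=\Ep[XX^T]-\Sigma$. Put
\[
\Delta_K:=\sum_{m=1}^KK^{m/2}\|h_m\|_*.
\]
Then $\Delta_K=0$ if and only if the mixed moments of $X$ and $Y$ agree up to order $K$. The following is our main result.

\begin{theorem}[Comparison of distributions by moments]\label{thm: main}
For all $p\ge1$ and $K\ge2$,
\[
\rho(X,Y)\le C\Big\{\frac{\log^{3/2}(pK)}{\sqrt K}+\Delta_K\Big\}.
\]
Moreover,
\[
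\sup_{s\in\RR}\big|\Pr(\max_jX_j\le s)-\Pr(\max_jY_j\le s)\big|\le C\Big\{\frac{(1+a_p)\log(pK)}{\sqrt K}+\Delta_K\Big\}.
\]
\end{theorem}
\begin{proof}
See Section \ref{sec: proofs 2}.
\end{proof}

Applying the theorem to $(X,-X)$ and $(Y,-Y)$, which does not change $\Delta_K$, gives the first bound for all rectangles. When the moments agree exactly, the statement is affine invariant.

\begin{corollary}[Polytopes]\label{cor: polytopes}
Let $\zeta$ be a Gaussian vector in $\RR^d$, and let $\xi$ be a random vector with the same mixed moments up to order $K$. If $A$ is an intersection of $p$ closed half-spaces, then, whatever the value of $d$,
\[
|\Pr(\xi\in A)-\Pr(\zeta\in A)|\le C\log^{3/2}(pK)/\sqrt K.
\]
\end{corollary}
\begin{proof}
A linear form of zero variance equals the same constant under both laws. Standardize the other linear forms that define $A$, and apply Theorem \ref{thm: main} with $\Delta_K=0$.
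\end{proof}

\begin{remark}[On the proof strategy]
Suppose that $\Delta_K=0$. Polynomials of degree at most $K/2$ then have the same $L^2$ norm under the two laws. However, a polynomial that approximates an indicator under the law of $Y$ need not do so under the law of $X$, which may be supported on finitely many points. We therefore use a polynomial partition of unity $q_0+q_1+\dots+q_p=1$, in which $q_0$ approximates the indicator of a slightly enlarged orthant and $q_j$ is negligible on the half-space $\{x_j\le t_j\}$. The latter property involves only one coordinate, and it can be certified by the $L^2$ norms of two further polynomials. Hence it transfers from $Y$ to $X$. The errors are exponentially small, so we can afford to add $p$ of them.
\end{remark}

\begin{remark}[On the norm]
The norm $\|\cdot\|_*$ dominates the entrywise maximum norm used in \cite{CCK15}. We do not know whether Theorem \ref{thm: main} holds with the entrywise norm. For covariances this does not matter, since one can first take $Y$ to have the covariance of $X$ and then apply Theorem 2 of \cite{CCK15}.
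\end{remark}

The next example shows that (\ref{eq: intro}) is sharp up to a logarithmic factor. We have not determined the optimal power of the logarithm.

\begin{example}[Partial converse of Theorem \ref{thm: main}]
Let $p\ge2$ and $k=\lceil K/2\rceil$, and let $H_l$ be the orthonormal Hermite polynomials. Choose $s$ with $1/(4p)\le1-\Phi(s)\le1/(2p)$ and $H_k(s)\ne0$. By the Chebyshev-Markov-Stieltjes theory (\cite{A65}, Chapters 1 and 2), there is a law $\mu$ with the moments of $N(0,1)$ up to order $2k$ such that
\[
\omega:=\mu(\{s\})=1\Big/\sum_{l=0}^kH_l(s)^2,\qquad \mu((s,\infty))\le1-\Phi(s).
\]
Mehler's formula gives $\sum_lr^lH_l(s)^2\le(1-r^2)^{-1/2}e^{s^2/2}$ for $0<r<1$. Taking $r=e^{-1/k}$ and using $\phi(s)\ge s(1-\Phi(s))$, we get
\[
\omega\ge c\,\phi(s)/\sqrt K\ge cp^{-1}\sqrt{(\log p)/K}.
\]
Let $X_1,\dots,X_p$ be independent with law $\mu$, and let $\Sigma=I$. Then $\Delta_K=0$. With $a=\mu((-\infty,s])\ge1-1/(2p)$, we have
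\[
\Pr(\max_jX_j=s)=a^p-(a-\omega)^p\ge(1-e^{-p\omega})/2.
\]
Since $\max_jY_j$ has no atoms, the Kolmogorov distance between the two maxima is at least $c\min\{1,\sqrt{(\log p)/K}\}$. \qed
\end{example}

\subsection{Central limit theorem under cumulant conditions}

Suppose now that $X$ is centered with covariance matrix $\Sigma$, and let $\kappa_m$ be the tensor of its joint cumulants of order $m$. The hypothesis below is a vector form of the Statulevi\v{c}ius condition \cite{SS91}.

\begin{proposition}[High-dimensional method of cumulants]\label{prop: cumulants}
Let $\gamma\ge0$, $\Theta\ge2$ and $3\le K_0\le\infty$. Suppose that $X$ has finite moments of every integer order $m\le K_0$, and that
\[
\|\kappa_m\|_*\le(m!)^{1+\gamma}\,\Theta^{-(m-2)}\qquad\text{for }3\le m\le K_0.
\]
Then, with $\nu=\max\{7,1+3\gamma\}$ and a constant $C_\gamma$ depending only on $\gamma$,
\[
\rho(X,Y)\le C_\gamma\log^{3/2}(p\Theta)\,\big(\Theta^{-1/\nu}+K_0^{-1/2}\big).
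\]
\end{proposition}
\begin{proof}
See Section \ref{sec: proofs 2}.
\end{proof}

\begin{example}[Regression with dependent errors]
Let $X_j=n^{-1/2}\sum_{i=1}^ne_ix_{ij}$, where the regressors are non-stochastic, $|x_{ij}|\le B$, and each $X_j$ has unit variance. Suppose that the errors $e_i$ are centered and satisfy
\[
\sum_{i_1,\dots,i_m}|\mathrm{cum}(e_{i_1},\dots,e_{i_m})|\le nA^m(m!)^{1+\gamma},\qquad m\ge3,
\]
where $AB\ge1$. This is a quantitative form of Brillinger's mixing condition. It presupposes no ordering or geometry of the index set, and bounds of this type are known for many dependent models; see \cite{DJS22}. By multilinearity of cumulants, $\|\kappa_m\|_*\le(m!)^{1+\gamma}n(AB/\sqrt n)^m$, so we may take $\Theta=\sqrt n/(AB)^3$. For fixed $A,B$ and $\gamma\le2$, we obtain $\rho(X,Y)\to0$ whenever $\log p=o(n^{1/21})$. We do not expect this exponent to be optimal. The point is that $p$ may grow exponentially in a power of $n$ under a condition on cumulants alone.
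\end{example}

\section{Limited Independence and Anti-concentration}\label{sec: limited}

Random vectors are {\em $K$-wise independent} if every $K$ of them are independent. Their sum then has the same moments up to order $K$ as a sum of independent vectors. Comparing the two sums directly gives a much better rate than Proposition \ref{prop: cumulants}.

\begin{theorem}[Central limit theorem under limited independence]\label{thm: limited}
Let $Z_1,\dots,Z_n$ be $K$-wise independent centered random vectors in $\RR^p$ with $|Z_{ij}|\le\delta$ and $\sum_i\Ep[Z_{ij}^2]=1$ for all $i,j$. Let $S=\sum_iZ_i$, let $\bar S$ be a sum of independent vectors with the same individual laws, and let $Y$ be centered Gaussian with the covariance of $S$. Then
\[
\rho(S,Y)\le\rho(\bar S,Y)+C\log^{3/2}(pK)\,(K^{-1/2}+\delta).
\]
\end{theorem}
\begin{proof}
See Section \ref{sec: proofs 3}.
\end{proof}

For $\delta=B/\sqrt n$, Corollary 1 of \cite{CCKK26} gives $\rho(\bar S,Y)\le CB\log^{3/2}(ep)\sqrt{\log(en)/n}$. Hence, for $K\le n$,
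\[
\rho(S,Y)\le C\log^{3/2}(pn)\Big\{\frac1{\sqrt K}+B\sqrt{\frac{\log n}{n}}\Big\}.
\]
For random signs we need no condition at all on the summands, so the sums need not be close to Gaussian.

\begin{theorem}[Comparison for random signs]\label{thm: signs}
Let $\eps_1,\dots,\eps_n$ be independent Rademacher variables, and let $\eta_1,\dots,\eta_n$ be $K$-wise independent Rademacher variables. Then for all $a_1,\dots,a_n\in\RR^p$,
\[
\rho\Big(\sum_{i=1}^n\eta_ia_i,\ \sum_{i=1}^n\eps_ia_i\Big)\le C\,\frac{\log^{3/2}(pK)}{\sqrt K}.
\]
\end{theorem}
\begin{proof}
See Section \ref{sec: proofs 3}.
\end{proof}

\begin{remark}[Consequences]
Theorem \ref{thm: signs} says that $O(\epsilon^{-2}\log^3(p/\epsilon))$-wise independence determines, within $\epsilon$, the fraction of $\{-1,1\}^n$ that lies in any intersection of $p$ half-spaces. Since $K$-wise independent signs can be generated from $O(K\log n)$ random bits, it gives a pseudorandom generator for polytopes with seed length $O(\epsilon^{-2}\log^3(p/\epsilon)\log n)$. Taking the $a_i$ to be the observations, it shows that the Rademacher multiplier bootstrap for maxima can be run with such signs, for every data set. For constant $\epsilon$ it also contains Bazzi's theorem, with $\log^3p$ in place of $\log^2p$; the proof uses no switching lemma.
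\end{remark}

Theorem \ref{thm: signs} rests on the following inequality. Part (i) is a smoothed Littlewood-Offord bound for maxima, close to the one in \cite{OST22}, and its proof adapts an idea of Kane \cite{K14}. Part (ii) shows that the probability of an orthant changes little when a few randomly chosen signs are made to act against, or in favor of, all the constraints at once.

\begin{theorem}[Anti-concentration]\label{thm: anticoncentration}
Let $a_1,\dots,a_n\in\RR^p$ satisfy $\sum_i\tanh^2(a_{ij})=k>0$ for every $j$. Put $W=\sum_i\eps_ia_i$ and $F(b)=\Ep[\pi_0(W-b)]$ for $b\in\RR^p$.

(i) For every $s>0$,
\[
0\le F(b+s)-F(b)\le Cs\sqrt{\log(p+1)/k}.
\]

(ii) Let $R\subset\{1,\dots,n\}$ contain each index independently with probability $\theta\le1/2$, independently of the signs. Put $W_j^\pm=\sum_{i\notin R}\eps_ia_{ij}\pm\sum_{i\in R}\log\cosh a_{ij}$. Then
\[
|\Ep[\pi_0(W^\pm-b)]-F(b)|\le C\theta\sqrt{k\log(p+1)}.
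\]
\end{theorem}
\begin{proof}
See Section \ref{sec: proofs 3}.
\end{proof}

\section{Proofs for Section \ref{sec: comparison}}\label{sec: proofs 2}

\subsection{Preliminaries}

In the proofs of Theorems \ref{thm: main}, \ref{thm: limited} and \ref{thm: signs} we set
\begin{equation}\label{eq: parameters}
L=\lceil2\log(pK)\rceil,\qquad k=\lfloor K/1000\rfloor,\qquad D=200k,
\end{equation}
so that $pe^{-L/2}\le1/K$. We assume that $k\ge2L$. Otherwise $\log(pK)/\sqrt K\ge c$, and the assertions are trivial.

If $q_0+\dots+q_p=1$, then for all $x,t\in\RR^p$,
\begin{align}
1(x\le t)&\le|q_0|+\sum_{j=1}^p|q_j|\,1(x_j\le t_j),\label{eq: inside}\\
1(x\not\le t)&\le|1-q_0|+\sum_{j=1}^p|q_0|\,1(x_j\ge t_j).\label{eq: outside}
\end{align}
The weights $\pi_j$ sum to one. For $1\le j\le p$ they satisfy
\begin{equation}\label{eq: weights}
\pi_j(z)\le e^{z_j},\qquad\pi_0(z)\le e^{-z_j}.
\end{equation}
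For $0\le j\le p$, $z\in\RR^p$ and $w\in\CC^p$ with $|w|_\infty\le1$, we also have
\begin{equation}\label{eq: complex weights}
|\pi_j(z+w)|\le14\,\pi_j(z).
\end{equation}
Indeed, the modulus of the numerator grows at most by the factor $e$, and the real part of the denominator shrinks at most by the factor $e^{-1}\cos1$.

The next lemma replaces a half-line by two polynomials.

\begin{lemma}\label{lem: step}
Let $L,D\ge1$ be integers. For each $s\in\RR$ there is a real polynomial $\chi_s$ of degree less than $D$, with coefficients bounded and continuous in $s$, such that for all $y\in\RR$ and $w\in\CC$ with $|w|\le1$,
\begin{align}
1(y\le s)&\le2|\chi_s(y)|+2|y|^D/D!,\label{eq: step lower}\\
|\chi_s(y+w)|&\le C\big\{1(y\le s+7L)+e^{-L}+|y+w|^D/D!\big\}.\label{eq: step upper}
\end{align}
\end{lemma}
\begin{proof}
See the Appendix.
\end{proof}

We use two known anti-concentration bounds for a centered Gaussian vector with unit variances. For $\epsilon>0$, $t\in\RR^p$ and $s\in\RR$,
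\begin{align}
\Pr(Y\le t+\epsilon)-\Pr(Y\le t)&\le\epsilon(\sqrt{2\log p}+2),\label{eq: nazarov}\\
\Pr(|\max_jY_j-s|\le\epsilon)&\le4\epsilon(a_p+1).\label{eq: cck}
\end{align}
The first is Nazarov's inequality \cite{N03,CCK17N}, and the second is Theorem 3(i) of \cite{CCK15}.

Finally, we recall three standard facts about Hermite expansions when $\Sigma$ is nonsingular. Let $\Pi_l$ be the orthogonal projection, in $L^2$ of the law of $Y$, onto the polynomials of degree at most $l$, with $\Pi_l=0$ for $l<0$. For $0<\alpha<1$ let $T_\alpha f(x)=\Ep[f(\alpha x+\sqrt{1-\alpha^2}\,Y)]$.
\begin{itemize}
\item[(H1)] The operator $(I-\Pi_l)T_\alpha$ has $L^2$ norm at most $\alpha^l$, for every integer $l$.
\item[(H2)] For smooth $f$ with bounded derivatives, $\partial_v\Pi_lf=\Pi_{l-1}\partial_vf$, where $\partial_v$ is the derivative in the direction $v$.
\item[(H3)] If $Q$ has degree less than $l$, then $\|Y_jQ(Y)\|_2\le2\sqrt l\,\|Q(Y)\|_2$.
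\end{itemize}
They follow from $T_\alpha H_l=\alpha^lH_l$, $H_l'=\sqrt lH_{l-1}$ and $yH_l=\sqrt{l+1}H_{l+1}+\sqrt lH_{l-1}$, applied in orthonormal coordinates. They extend to complex functions and directions by linearity.

\subsection{Proof of Theorem \ref{thm: main}}

We may assume that $\Delta_K\le1$. We may also assume that $\Sigma$ is nonsingular. To see this, replace $X$ and $Y$ by $\sqrt{1-\tau^2}\,X+\tau G$ and $\sqrt{1-\tau^2}\,Y+\tau G$, where $G\sim N(0,I)$ is independent of both. This multiplies $h_m$ by $(1-\tau^2)^{m/2}$. As $\tau\to0$, the quantity $a_p$ converges, and the Kolmogorov distances are lower semicontinuous.

Put $r=1/(2\sqrt k)$ and $\lambda=L/\sqrt k$. For functions defined on a complex neighborhood of $\RR^p$, let
\[
\|f\|_{(r)}=\sup\{\|f(Y+v)\|_2:v\in\CC^p,\ |v|_\infty\le r\}.
\]
The proof has four steps.

{\bf Step 1}. This step transfers $L^2$ norms from $Y$ to $X$. We claim that every real polynomial $Q$ of degree at most $K/2$ satisfies
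\begin{equation}\label{eq: transfer}
\Ep[Q(X)^2]\le\Ep[Q(Y)^2]+\Delta_K\|Q\|_{(r)}^2\le2\|Q\|_{(r)}^2.
\end{equation}
For every polynomial $P$ of degree at most $K$,
\[
\Ep[P(X)]=\Ep[P(Y)]+\sum_{m=1}^K\frac{1}{m!}\langle h_m,\Ep[\nabla^mP(Y)]\rangle.
\]
For $P(x)=(z^Tx)^l$ this is a restatement of (\ref{eq: hermite moments}), and such polynomials span the space. Take $P=Q^2$. The function $g(v)=\Ep[Q(Y+v)^2]$ is bounded in modulus by $\|Q\|_{(r)}^2$ on $\{|v|_\infty\le r\}$. If $|v_l|_\infty\le1$ for each $l$, Cauchy's estimate for $g(z_1v_1+\dots+z_mv_m)$ on $\{|z_l|\le r/m\}$ gives
\[
|\partial_{v_1}\cdots\partial_{v_m}g(0)|\le(m/r)^m\|Q\|_{(r)}^2.
\]
Since $m^m/m!\le e^m$ and $e/r\le\sqrt K$, the claim follows.

{\bf Step 2}. This step constructs the partition of unity. Fix $b\in\RR^p$, and let $\alpha=e^{-L/k}\ge1/2$. For $0\le j\le p$, define
\[
f_j(x)=\pi_j(\sqrt k(x-\alpha b)),\qquad\psi_j=T_\alpha f_j,\qquad q_j=\Pi_k\psi_j.
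\]
Then $0\le\psi_j\le1$ and $\sum_j\psi_j=\sum_jq_j=1$. Since $k(1-\alpha^2)/2\le L$, (\ref{eq: weights}) gives, for $j\ge1$,
\[
\psi_j(x)\le e^{\alpha\sqrt k(x_j-b_j)+L},\qquad\psi_0(x)\le e^{-\alpha\sqrt k(x_j-b_j)+L}.
\]
Consequently,
\begin{equation}\label{eq: margins}
\psi_j(x)\le e^{-L}\ \text{ if }x_j\le b_j-4\lambda,\qquad\psi_0(x)\le e^{-L}\ \text{ if }x_j\ge b_j+4\lambda.
\end{equation}
By (\ref{eq: complex weights}), $f_j$ and $\psi_j$ extend holomorphically, and for real $x$ and $|v|_\infty\le2r$,
\begin{equation}\label{eq: complex psi}
|f_j(x+v)|\le14,\qquad|\psi_j(x+v)|\le14\,\psi_j(x).
\end{equation}
Let $|v|_\infty\le r$. Cauchy's estimate gives $|\partial_v^mf_j|\le14\,m!\,2^{-m}$ on $\RR^p$, and we have $\partial_v^m\psi_j=\alpha^mT_\alpha\partial_v^mf_j$. By Taylor expansion and (H2),
\[
(\psi_j-q_j)(\cdot+v)=\sum_{m\ge0}\frac{\alpha^m}{m!}(I-\Pi_{k-m})T_\alpha\partial_v^mf_j.
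\]
By (H1), the $m$th term has $L^2$ norm at most $14\,\alpha^k2^{-m}$. Hence
\begin{equation}\label{eq: truncation}
\|\psi_j-q_j\|_{(r)}\le28e^{-L},\qquad\|q_j\|_{(r)}\le42.
\end{equation}

{\bf Step 3}. This step transfers smallness on a half-space. Let $q$ be a real polynomial of degree at most $k$ with $\|q\|_{(r)}\le42$. Let $1\le j\le p$, $\sigma\in\{-1,1\}$ and $s\in\RR$. We claim that if
\begin{equation}\label{eq: hypothesis}
\|q(Y+v)\,1(\sigma Y_j\le s+7\lambda)\|_2\le42e^{-L}\quad\text{whenever }|v|_\infty\le r,
\end{equation}
then
\begin{equation}\label{eq: conclusion}
\|q(X)\,1(\sigma X_j\le s)\|_2\le Ce^{-L}.
\end{equation}
Put $u(x)=\sigma\sqrt k\,x_j$, and define
\[
Q_1=\chi_{\sqrt ks}(u)\,q,\qquad Q_2=u^Dq/D!.
\]
Both have degree at most $201k\le K/2$. By (\ref{eq: step lower}),
\[
|q(x)|\,1(\sigma x_j\le s)\le2|Q_1(x)|+2|Q_2(x)|.
\]
For $|v|_\infty\le r$ we have $u(Y+v)=u(Y)+w$ with $|w|\le1/2$. Applying (H3) $D$ times, and using $D!\ge(D/e)^D$, we get
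\[
\|Q_2\|_{(r)}\le42\Big(\frac{e(2\sqrt{201}\,k+1/2)}{200k}\Big)^{200k}\le42e^{-L}.
\]
Then (\ref{eq: step upper}) and (\ref{eq: hypothesis}) give $\|Q_1\|_{(r)}\le Ce^{-L}$. Now (\ref{eq: conclusion}) follows by applying (\ref{eq: transfer}) to $Q_1$ and $Q_2$.

{\bf Step 4}. Fix $t\in\RR^p$. First take $b=t+11\lambda$. By (\ref{eq: margins}), (\ref{eq: complex psi}) and (\ref{eq: truncation}), for each $j\ge1$ the polynomial $q_j$ satisfies (\ref{eq: hypothesis}) with $\sigma=1$ and $s=t_j$. So (\ref{eq: inside}) and (\ref{eq: conclusion}) give
\[
\Pr(X\le t)^{1/2}\le\|q_0(X)\|_2+Cpe^{-L}.
\]
By (\ref{eq: transfer}), the contractivity of $\Pi_k$, and (\ref{eq: margins}),
\[
\Ep[q_0(X)^2]\le\Ep[\psi_0(Y)^2]+C\Delta_K\le\Pr(Y\le t+15\lambda)+e^{-L}+C\Delta_K.
\]
Therefore,
\begin{equation}\label{eq: upper}
\Pr(X\le t)\le\Pr(Y\le t+15\lambda)+C(\Delta_K+K^{-1}).
\end{equation}

For the reverse inequality, take $b=t-11\lambda$. Now $q_0$ satisfies (\ref{eq: hypothesis}) with $\sigma=-1$ and $s=-t_j$, for every $j\ge1$. So (\ref{eq: outside}) and (\ref{eq: conclusion}) give
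\[
\Pr(X\not\le t)^{1/2}\le\|1-q_0(X)\|_2+Cpe^{-L}.
\]
Since $1-q_0=\Pi_k(1-\psi_0)$ and $1-\psi_0=\sum_{j\ge1}\psi_j$, we have in the same way
\[
\Ep[(1-q_0(X))^2]\le\Pr(Y\not\le t-15\lambda)+pe^{-L}+C\Delta_K.
\]
Therefore,
\begin{equation}\label{eq: lower}
\Pr(X\le t)\ge\Pr(Y\le t-15\lambda)-C(\Delta_K+K^{-1}).
\end{equation}
Note that $\lambda\le C\log(pK)/\sqrt K$. Combining (\ref{eq: upper}) and (\ref{eq: lower}) with (\ref{eq: nazarov}) proves the first assertion. Taking $t=(s,\dots,s)^T$ and using (\ref{eq: cck}) proves the second. \qed

\subsection{Proof of Proposition \ref{prop: cumulants}}

Let $K=\min\{K_0,\lfloor c_\gamma\Theta^{2/\nu}\rfloor\}$, where $c_\gamma\le1/8$ will be chosen below. If $K<3$, the assertion is trivial. The left side of (\ref{eq: hermite moments}) equals $\exp(\sum_{l\ge3}\langle\kappa_l,z^{\otimes l}\rangle/l!)$. Hence $h_1=h_2=0$. By the properties of $\|\cdot\|_*$, for $m\le K$ and $s>0$,
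\[
\|h_m\|_*\le m!\,s^{-m}e^{A(s)},\qquad A(s):=\sum_{l=3}^K\|\kappa_l\|_*\,s^l/l!.
\]
For $3\le l\le K$ we have $l!\le6K^{l-3}$. Thus $A(s)\le2\cdot6^\gamma s^3/\Theta$, provided that $K^\gamma s\le\Theta/2$. The choice $s=(m\Theta)^{1/3}$ meets this condition, because $K^{1+3\gamma}\le\Theta^2/8$. It gives
\[
\|h_m\|_*\le(C'_\gamma m^2/\Theta)^{m/3},
\]
where $C'_\gamma$ depends only on $\gamma$. Choose $c_\gamma$ so small that $C'_\gamma K^{7/2}\le\Theta/8$. Then for $3\le m\le K$,
\[
K^{m/2}\|h_m\|_*\le2^{-m}(m/K)^{2m/3}\le2^{-m}(m/K)^2.
\]
Hence $\Delta_K\le C/K^2$, and Theorem \ref{thm: main} completes the proof. \qed

\section{Proofs for Section \ref{sec: limited}}\label{sec: proofs 3}

\subsection{A comparison lemma}

We keep the parameters (\ref{eq: parameters}), with $k\ge2L$, and put $\theta=L/k$. Let $R\subset\{1,\dots,n\}$ contain each index independently with probability $\theta$, independently of everything else.

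\begin{lemma}\label{lem: product}
Let $U_1,\dots,U_n$ be independent bounded centered random vectors in $\RR^p$. Suppose that for each $j$ there is a set $J_j$ of at most $101k$ indices such that
\[
|U_{ij}|\le1/10\ \text{ for }i\notin J_j,\qquad\sum_{i\notin J_j}\Ep[U_{ij}^2]\le2k.
\]
Let $U_1',\dots,U_n'$ be $K$-wise independent with the same individual laws. Put $W=\sum_iU_i$, $W'=\sum_iU_i'$, and
\[
W_j^\pm=\sum_{i\notin R}U_{ij}\pm\sum_{i\in R}\log\Ep[e^{\pm U_{ij}}].
\]
Then for every $t\in\RR^p$,
\[
\Ep[\pi_0(W^+-t+8L)]-C/K\le\Pr(W'\le t)\le\Ep[\pi_0(W^--t-8L)]+C/K.
\]
\end{lemma}

\begin{proof}
Say that a function of $U=(U_1,\dots,U_n)$ has degree at most $l$ if it is a finite sum of bounded measurable functions, each involving at most $l$ of the vectors. For such a function $Q$ with $l\le K/2$, we have $\|Q(U')\|_2=\|Q(U)\|_2$. Let $f=\sum_Af^A$ be the Hoeffding decomposition over subsets $A$ of $\{1,\dots,n\}$, and now let $\Pi_kf=\sum_{|A|\le k}f^A$. The components are given by explicit integrals, so $\Pi_k$ is linear pointwise. Norms below refer to $U$ unless $U'$ is displayed.

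{\bf Step 1}. This step gives a substitute for (H3). Fix $j$, and let $u=\sum_{i\notin J_j}U_{ij}$. Let $f$ have degree less than $l$, and put $g=uf$. Write $\Ep_i$ for integration over $U_i$, and $N_i=I-\Ep_i$. Since $U_{ij}$ is centered,
\[
\Ep[g\,U_{ij}f]=\Ep[(N_ig)U_{ij}(\Ep_if)]+\Ep[(\Ep_ig)U_{ij}(N_if)]+\Ep[(N_ig)U_{ij}(N_if)].
\]
We have $\sum_i\|N_ig\|_2^2\le l\|g\|_2^2$ and $\|U_{ij}\Ep_ig\|_2^2\le\Ep[U_{ij}^2]\|g\|_2^2$, and the same holds for $f$. Summing over $i\notin J_j$ and applying the Cauchy-Schwarz inequality, we get
\[
\|uf\|_2\le(2\sqrt{2kl}+l/10)\|f\|_2.
\]
For $l\le201k$ the factor on the right is at most $61k$. Hence, if $q$ has degree at most $k$,
\begin{equation}\label{eq: power}
\|u^Dq/D!\|_2\le(61e/200)^{200k}\|q\|_2\le e^{-L}\|q\|_2.
\end{equation}

{\bf Step 2}. This step transfers smallness on a half-space. Let $q$ have degree at most $k$, with $\|q\|_2\le1$. Let $\sigma\in\{-1,1\}$ and $s\in\RR$. We claim that
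\begin{equation}\label{eq: product transfer}
\|q(U')\,1(\sigma W_j'\le s)\|_2\le C\|q\,1(\sigma W_j\le s+7L)\|_2+Ce^{-L}.
\end{equation}
Write $W_j=V+u$, where $V=\sum_{i\in J_j}U_{ij}$, and define
\[
Q_1=\chi_{s-\sigma V}(\sigma u)\,q,\qquad Q_2=u^Dq/D!.
\]
Both have degree at most $302k\le K/2$. By (\ref{eq: step lower}), the left side of (\ref{eq: product transfer}) is at most
\[
2\|Q_1(U')\|_2+2\|Q_2(U')\|_2=2\|Q_1\|_2+2\|Q_2\|_2.
\]
The claim follows from (\ref{eq: step upper}) with $w=0$, and (\ref{eq: power}).

{\bf Step 3}. This step gives a substitute for (H1). Suppose that $|f_R|\le1$ and that $f_R$ does not depend on $(U_i)_{i\in R}$. Let $\psi=\Ep_R[f_R]$, the average over $R$. Then $f_R^A=0$ unless $A\cap R=\emptyset$. By the Cauchy-Schwarz inequality,
\[
\|\psi^A\|_2^2\le(1-\theta)^{|A|}\,\Ep_R\|f_R^A\|_2^2.
\]
Summing over $|A|>k$, we obtain
\begin{equation}\label{eq: product tail}
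\|\psi-\Pi_k\psi\|_2^2\le(1-\theta)^k\le e^{-L}.
\end{equation}

{\bf Step 4}. Both $e^{W_j^--W_j}$ and $e^{W_j-W_j^+}$ have mean one. For the upper bound, put
\[
\psi_j=\Ep_R[\pi_j(W^--t-8L)],\qquad q_j=\Pi_k\psi_j,
\]
so that $\sum_jq_j=1$. For $j\ge1$, (\ref{eq: weights}) gives
\[
\Ep[\psi_j^2\,1(W_j\le t_j+7L)]\le e^{-L}\,\Ep[e^{W_j^--W_j}]=e^{-L}.
\]
By (\ref{eq: product tail}) and (\ref{eq: product transfer}), $\|q_j(U')1(W_j'\le t_j)\|_2\le Ce^{-L/2}$. Hence, by (\ref{eq: inside}),
\[
\Pr(W'\le t)^{1/2}\le\|q_0\|_2+Cpe^{-L/2}\le(\Ep[\psi_0])^{1/2}+C/K.
\]
Squaring gives the upper bound.

For the lower bound, put instead $\psi_0=\Ep_R[\pi_0(W^+-t+8L)]$ and $q_0=\Pi_k\psi_0$. For $j\ge1$, (\ref{eq: weights}) gives
\[
\Ep[\psi_0^2\,1(W_j\ge t_j-7L)]\le e^{-L}\,\Ep[e^{W_j-W_j^+}]=e^{-L}.
\]
By (\ref{eq: product tail}), (\ref{eq: product transfer}) with $\sigma=-1$, and (\ref{eq: outside}),
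\[
\Pr(W'\not\le t)^{1/2}\le\|1-q_0\|_2+Cpe^{-L/2}\le(1-\Ep[\psi_0])^{1/2}+C/K.
\]
Squaring completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm: limited}}

If $\delta^{-2}<2$, there is nothing to prove. Otherwise, replace $K$ by $\min\{K,\lfloor\delta^{-2}\rfloor\}$. It then suffices to obtain the error $C\log^{3/2}(pK)/\sqrt K$ when $K\delta^2\le1$. In this case $\sqrt k\,\delta\le1/10$, so Lemma \ref{lem: product} applies with $U_i'=\sqrt kZ_i$ and $J_j=\emptyset$.

Since $\Ep[e^{\pm U_{ij}}]\le1+\Ep[U_{ij}^2]$, we have
\[
\Ep[e^{W_j-W_j^-}]=\Ep[e^{W_j^+-W_j}]=\prod_i\big(1-\theta+\theta\,\Ep[e^{U_{ij}}]\Ep[e^{-U_{ij}}]\big)\le e^{3\theta k}=e^{3L}.
\]
By (\ref{eq: weights}), on the event $\{W_j>t_j+12L\}$,
\[
\pi_0(W^--t-8L)\le e^{-4L}e^{W_j-W_j^-}.
\]
Similarly, on the event $\{W\le t-12L\}$,
\[
1-\pi_0(W^+-t+8L)\le e^{-4L}\sum_{j=1}^pe^{W_j^+-W_j}.
\]
Inserting these bounds in Lemma \ref{lem: product} and rescaling, we get, for every $t$,
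\[
\Pr(\bar S\le t-12L/\sqrt k)-C/K\le\Pr(S\le t)\le\Pr(\bar S\le t+12L/\sqrt k)+C/K.
\]
Replacing $\bar S$ by $Y$ costs $\rho(\bar S,Y)$, and (\ref{eq: nazarov}) finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm: anticoncentration}}

Put $\tau_{ij}=\tanh a_{ij}$, $\tau_{i0}=0$ and $M=\sqrt{2k\log(p+1)}$. Fix a set $R$ and a vector $z^0\in\RR^p$, and let $z=z^0+\sum_{i\notin R}\eps_ia_i$. For $i\notin R$, define
\[
I_i=\Ep\Big[\eps_i\sum_{j=0}^p\pi_j(z)\tau_{ij}\Big].
\]
By the maximal inequality for Rademacher sums,
\begin{equation}\label{eq: budget}
\sum_{i\notin R}I_i\le\Ep\Big[\max_{0\le j\le p}\sum_{i\notin R}\eps_i\tau_{ij}\Big]\le M.
\end{equation}
We show that each quantity of interest is bounded by a multiple of this sum.

Fix $i\notin R$, and condition on all signs other than $\eps_i$. Let $z'=z-\eps_ia_i$, and let $\ell\in\RR^p$ have coordinates $\log\cosh a_{ij}$. Put
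\[
w_j=\pi_j(z'+\ell),\qquad m_1=\sum_jw_j\tau_{ij},\qquad m_2=\sum_jw_j\tau_{ij}^2.
\]
From $e^{\pm a}=(1\pm\tanh a)\cosh a$ and $1/\cosh a=(1-\tanh^2a)\cosh a$, we obtain
\begin{equation}\label{eq: cavity}
\pi_j(z'\pm a_i)=\frac{w_j(1\pm\tau_{ij})}{1\pm m_1},\qquad\pi_0(z'-\ell)=\frac{w_0}{1-m_2}.
\end{equation}
Hence the conditional mean of $\eps_i\sum_j\pi_j(z)\tau_{ij}$ is
\[
\iota:=\frac12\Big(\frac{m_1+m_2}{1+m_1}-\frac{m_1-m_2}{1-m_1}\Big)=\frac{m_2-m_1^2}{1-m_1^2},
\]
and $\Ep[\iota]=I_i$. Since $\tau_{i0}=0$, we have $w_0\le1-m_2$. By the Cauchy-Schwarz inequality we also have $m_1^2\le(1-w_0)m_2$, which yields
\begin{equation}\label{eq: iota}
\frac{w_0m_2}{1-m_1^2}\le\iota.
\end{equation}

{\em Part (ii)}. The conditional mean of $\pi_0(z)$ is $w_0/(1-m_1^2)$. Replacing $\eps_ia_i$ by $\ell$ decreases it by $w_0m_1^2/(1-m_1^2)\le\iota$. Replacing $\eps_ia_i$ by $-\ell$ increases it by
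\[
\frac{w_0}{1-m_2}-\frac{w_0}{1-m_1^2}=\frac{w_0}{1-m_2}\,\iota\le\iota.
\]
For either choice of sign, let $g(R)=\Ep[\pi_0(W^\pm-b)\mid R]$. By (\ref{eq: budget}),
\[
\sum_{i\notin R}|g(R\cup\{i\})-g(R)|\le M\qquad\text{for every }R.
\]
The derivative of $\Ep[g(R)]$ in $\theta$ equals $(1-\theta)^{-1}\Ep[\sum_{i\notin R}\{g(R\cup\{i\})-g(R)\}]$. Thus $|\Ep[g(R)]-g(\emptyset)|\le2\theta M$, which is the assertion.

{\em Part (i)}. Take $R=\emptyset$. By (\ref{eq: cavity}), the conditional mean of $\pi_0(z)\sum_j\pi_j(z)\tau_{ij}^2(1-\eps_i\tau_{ij})$ equals
\[
\frac{w_0(1+m_1^2)}{(1-m_1^2)^2}\sum_jw_j(\tau_{ij}^2-\tau_{ij}^4)\le\frac{2w_0m_2(1-m_2)}{(1-m_1^2)^2}\le2\iota.
\]
Here we used Jensen's inequality, $m_1^2\le m_2$, and (\ref{eq: iota}). Sum over $i$, and recall that $\sum_i\tau_{ij}^2=k$ for $j\ge1$. This gives
\[
k\,\Ep[\pi_0(z)(1-\pi_0(z))]\le2M+\Ep\Big[\max_{0\le j\le p}\sum_i\eps_i\tau_{ij}^3\Big]\le3M.
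\]
With $z^0=-b-s$, the expectation on the left is the derivative of $s\mapsto F(b+s)$. Integrating proves the assertion. \qed

\subsection{Proof of Theorem \ref{thm: signs}}

If $n\le K$, the two sums have the same law, so assume that $n>K$. Fix $t$, and consider the set of sign vectors $x$ with $\sum_ix_ia_i\le t$. Since the cube is finite, we can increase $t$ slightly and then perturb the $a_{ij}$, so that all of them are nonzero, without changing this set. As $n>k$, we can next multiply each constraint by a positive number so that $\sum_i\tanh^2(a_{ij})=k$ for every $j$.

Let $J_j=\{i:|a_{ij}|>1/10\}$. Then $|J_j|\le k/\tanh^2(1/10)\le101k$ and $\sum_{i\notin J_j}a_{ij}^2\le2k$. So Lemma \ref{lem: product} applies with $U_i=\eps_ia_i$ and $U_i'=\eta_ia_i$, and its vectors $W^\pm$ are those of Theorem \ref{thm: anticoncentration}. Put $\epsilon=L^{3/2}/\sqrt k$, and note that $\log(p+1)\le L$ and $1/K\le\epsilon$. By Lemma \ref{lem: product} and Theorem \ref{thm: anticoncentration}(ii),
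\[
F(t-8L)-C\epsilon\le\Pr(W'\le t)\le F(t+8L)+C\epsilon.
\]
By Theorem \ref{thm: anticoncentration}(i), it follows that
\[
F(t+L)-C\epsilon\le\Pr(W'\le t)\le F(t-L)+C\epsilon.
\]
Finally, (\ref{eq: weights}) gives $F(t-L)\le\Pr(W\le t)+e^{-L}$ and $F(t+L)\ge\Pr(W\le t)-pe^{-L}$. Hence $|\Pr(W'\le t)-\Pr(W\le t)|\le C\epsilon$. \qed

\appendix

\section{Proof of Lemma \ref{lem: step}}

Consider the entire function
\[
g(u)=\Big(\frac{\sin(u/2L)}{u/2L}\Big)^{2L}=\Ep[e^{iuV}],
\]
where $V$ is the average of $2L$ independent uniform variables on $[-1,1]$. On $\RR$ it is even, nonnegative and integrable, and $\int_\RR g\ge2\cos1>1$. Since $|V|\le1$, we have $|g^{(m)}(u)|\le e^{|\mathrm{Im}\,u|}$ for all $m\ge0$. Define
\[
\varphi(u)=\frac12-\int_0^ug\Big/\int_\RR g.
\]
On $\RR$, this function decreases from $1$ to $0$, and $\varphi(0)=1/2$. For $m\ge1$ and $u\in\CC$, we have $|\varphi^{(m)}(u)|\le e^{|\mathrm{Im}\,u|}$. In particular, $|\varphi(y+w)|\le1+e$ for $y\in\RR$ and $|w|\le1$.

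Suppose in addition that $y>7L$. We have $|g(u)|\le e^{|\mathrm{Im}\,u|}(2L/|u|)^{2L}$, and $\varphi(y+w+x)\to0$ as $x\to+\infty$. Integrating along this horizontal ray gives
\[
|\varphi(y+w)|\le e\int_0^\infty\Big(\frac{2L}{6L+x}\Big)^{2L}dx\le6e\cdot9^{-L}.
\]

Let $\chi_s$ be the Taylor polynomial of degree $D-1$ at the origin of $u\mapsto\varphi(u-s)$. Its coefficients are bounded and continuous in $s$, and
\[
|\varphi(u-s)-\chi_s(u)|\le e^{|\mathrm{Im}\,u|}\,|u|^D/D!,\qquad u\in\CC.
\]
Together with $1(y\le s)\le2\varphi(y-s)$, this gives (\ref{eq: step lower}). Together with the two bounds on $|\varphi(y+w)|$, it gives (\ref{eq: step upper}). \qed

\end{document}
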